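\documentclass[onecolumn,prl,floatfix]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{Interpolation exposes the frozen phase of random $K$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the whitening cores of all solutions of a random $K$-satisfiability formula. We prove that the freezing transition lies strictly below the satisfiability threshold whenever survey propagation is stable at that threshold. We prove this stability for every $K\ge4$. For $K=3$ it is a published numerical result, which we use but do not prove. A frozen phase had been established only for $K\ge9$. We also prove that for large $K$ the freezing transition is asymptotically at half of the satisfiability threshold.
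\end{abstract}

\maketitle

Random satisfiability (SAT) is the standard testing ground for ideas about average-case hardness. One such idea is that efficient algorithms find only solutions without frozen variables. If so, the density of constraints at which the last of these solutions disappears is a limit for all of them.

A random $K$-SAT formula has $N$ Boolean variables and $M=\lfloor\alpha N\rfloor$ independent clauses. Each clause is the disjunction of $K$ randomly signed literals on distinct, uniformly chosen variables. A {\it solution} makes every clause true. For each $K\ge3$ there is a threshold $\alpha_s(K)$ \cite{Carenini}: with high probability (w.h.p.) as $N\to\infty$, solutions exist below it and do not exist above it.

The cavity method predicts that $\alpha_s$ is the zero of the complexity computed from survey propagation (SP) \cite{MPZ,MMZ}. Ding, Sly and Sun proved this for large $K$ \cite{DSS}, and Achlioptas and Vorobyev have now proved it for all $K\ge3$ \cite{AV1,AV2}. Less is known about the {\it freezing transition} $\alpha_f$, above which every solution has a non-trivial whitening core. By exhaustive enumeration at $N\le100$, Ardelius and Zdeborov\'a estimated $\alpha_f=4.254\pm0.009$ in 3-SAT \cite{AZ}, where $\alpha_s=4.26678\ldots$ They expected $\alpha_f<\alpha_s$, but their data could not resolve the two points clearly.

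This letter addresses that separation analytically and reports two findings. The first is that $\alpha_f<\alpha_s$ for every $K\ge4$, and that close to $\alpha_s$ the core of {\it every} solution is essentially at least as large as SP predicts. The same proof covers 3-SAT given one numerical input, the stability of SP at $\alpha_s$ \cite{MPR,MMZ}. The second is the location of the transition at large $K$, namely $\alpha_f=2^{K-1}\ln2\,[1+O(K^{-1}\ln^2K)]$.

\paragraph*{Whitening and freezing ---}
Under an assignment $\sigma$, a variable {\it supports} a clause if its literal is the only true one in that clause. {\it Whitening} \cite{Parisi,MMW} starts from a solution and repeatedly declares a variable white if every clause it supports already contains a white variable. The variables that are never whitened form the {\it core}. They keep their values throughout the cluster of $\sigma$, i.e., its connected component under single flips \cite{ART,AZ}. We define $\alpha_f$ as the infimum of the densities at which w.h.p.\ no solution has an empty core. Clearly $\alpha_f\le\alpha_s$.

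The closest rigorous work is that of Achlioptas and Ricci-Tersenghi \cite{ART}. They proved $\alpha_f<\alpha_s$ for $K\ge9$ and left $K\le8$ open. For large $K$ they obtained $\alpha_f\le(4/5+o(1))2^K\ln2$. Braunstein, Dall'Asta, Semerjian and Zdeborov\'a \cite{BDSZ} predicted $\alpha_f\sim2^{K-1}\ln2$ from a non-rigorous cavity computation for hypergraph bicoloring. The point where {\it typical} solutions freeze is a different transition, located rigorously for a class of related models in \cite{MR}.

In the proofs the number of clauses is Poisson with mean $\alpha N$, and all literals are independent and uniform. By convention nobody supports a clause with a repeated variable. The probability that there is no such clause is bounded away from zero, so conditioning on this preserves statements that hold w.h.p. Adding clauses can only remove solutions and enlarge the cores of the remaining ones. Hence the return to fixed $M$ costs an arbitrarily small change of $\alpha$. We use the Mecke formula, the perturbation formula and the Poincar\'e inequality for Poisson processes \cite{LP}.

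\paragraph*{The complexity function ---}
Put $d=K-1$ and $\lambda=K\alpha_s/2$. Given a law on $[0,1)$ for a {\it survey} $x$, let $\eta$ be a product of $d$ independent surveys. Let $a$ and $b$ be independent, each a product of a Poisson$(\lambda)$ number of independent factors $1-\eta$. Set
\be
z=a+b-ab,\qquad p=\frac{(1-a)b}{z},\qquad q=\frac{a(1-b)}{z},\qquad s=\frac{ab}{z}.
\label{sp}
\ee
Here $p,q,s$ are the probabilities that a variable is forced one way, forced the other way, or free. The SP map sends the law of $x$ to the law of $p$.

We use the following results of Achlioptas and Vorobyev (Theorem~2 and Table~1 of \cite{AV1}; Theorem~1.1 and Sec.~1.4 of \cite{AV2}). For every $K\ge3$, the iterates of this map started from $x\equiv1/2$ converge weakly to a fixed law $\nu$ on $[0,1)$. This law is not concentrated at zero, it has $\E|\ln(1-x)|<\infty$, and its complexity vanishes:
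\be
\Sigma=\E\ln z-d\,\alpha_s\,\E\ln(1-x_1\cdots x_K)=0 .
\label{sigma}
\ee
Both terms are finite. Moreover $9.9323<\alpha_s(4)<9.9324$, $21.117<\alpha_s(5)<21.118$, and $0\le2^K\ln2-\alpha_s(K)\le2$ for $K\ge4$. Unless stated otherwise, surveys have law $\nu$. We write $m_j=\E x^j$ and $m=m_1$. The SP prediction for the frozen fraction is $\rho=2m=1-\E s>0$.

Multiplying $a$ by one more factor $1-\eta$ multiplies $z$ by $1-\eta q$ and changes $p$ into $(p+\eta s)/(1-\eta q)$. With $y$ a product of $d-1$ independent surveys, define
\be
\cG\phi(\eta)=\E\left[\frac{s}{1-\eta q}\,\phi\!\left(\frac{p+\eta s}{1-\eta q}\right)\right],
\qquad
\cL\phi(x)=d\lambda\,\E\left[y\,\cG\phi(xy)\right].
\label{op}
\ee
On Taylor coefficients, $\cG$ acts as the non-negative matrix $(G_{ij})_{i,j\ge0}$ given by
\[
\sum_{i,j}G_{ij}\,\eta^i\eta'^j=\E\,\frac{s}{1-\eta q-\eta'p-\eta\eta's}.
\]
This matrix is symmetric, and each column sums to $\E[s/(1-q)]=\E a$. The matrix of $\cL$ is $d\lambda\,m_{i+1}^{d-1}G_{ij}$. It is compact on $\ell^1$ because $m_i\to0$. We call its spectral radius $\mu$.

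The quantity $\E[x\,\cL^n1(x)]$ is the mean number of chains of $n$ steps along which the removal of one warning propagates to a given edge. By the Perron--Frobenius theorem its growth rate is $\mu$. Thus $\mu<1$ is the usual stability of SP against bug proliferation \cite{MPR,MMZ}. If it holds, choose $\mu'\in(\mu,1)$ and put $\phi=\sum_{n\ge0}(\cL/\mu')^n1$. Then, for some constant $C$,
\be
1\le\phi\le C,\qquad \cL\phi\le\mu'\phi\qquad\text{on }[0,1).
\label{phi}
\ee

\paragraph*{Local statistics of the solutions ---}
We first show that zero complexity constrains every solution, however atypical. The distance between two variables is the least number of clauses on a path joining them. Fix $R\ge1$. The {\it ball} of $v$ consists of $v$, the clauses containing a variable at distance less than $R$ from $v$, and their variables. Let $f(v,\sigma)\in\{0,1\}$ depend only on this rooted ball and on the values of $\sigma$ in it.

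At density $\alpha_s$ the ball converges in law to a tree $T$ with $|T|$ variables. Each variable of depth less than $R$ has Poisson$(\lambda)$ child clauses of each sign. Give each variable of depth $R$ Poisson$(\lambda)$ potential {\it warnings} of each sign. A warning is a unit clause that carries its own copy of $\eta$ and is present with probability $\eta$. Given the tree and the $\eta$'s, let $z_T$ be the probability that the tree and the present warnings are satisfiable together. Let $\langle\cdot\rangle$ be the average conditioned on that event.

A variable is {\it forced} by a present warning, or by a child clause whose other variables are all forced to falsify it. The tree is satisfiable exactly when no variable is forced both ways. Conditioning on the satisfiability of subtrees, from the leaves upward, reproduces (\ref{sp}) at each variable $v$, with a normalization $z_v$. In particular, the conditional probability $x_v$ that $v$ is forced to falsify its parent clause has law $\nu$. (For the root, read ``to be false''.) Also $z_T=\prod_vz_v$, so
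\be
\E\ln z_T=\E|T|\;\E\ln z .
\label{tree}
\ee
Let $f^*$ be the maximum of $f$ at the root over all assignments satisfying the tree and the present warnings, and put $\bar f=\E\langle f^*\rangle$. We claim that {\it for every $\epsilon>0$ there is $\delta>0$ such that, at density $\alpha_s-\delta$, w.h.p.\ every solution obeys}
\be
\sum_vf(v,\sigma)\le(\bar f+\epsilon)N .
\label{local}
\ee

To prove it, mark each variable independently with probability $\kappa$. For $\theta,\beta>0$ put
\[
H=\max_\sigma\Big[\theta\sum_{v\ \rm marked}f(v,\sigma)-\beta\,\#\{\text{clauses violated by }\sigma\}\Big].
\]
We bound $\E H$ at density $\alpha_s$. Reveal the marks and their balls, and call a variable {\it inner} if it is at distance less than $R$ from a mark. The unrevealed clauses form the original Poisson process restricted to the other variables. Equivalently, they are Poisson$(\alpha_sN)$ uniform clauses in which every literal of an inner variable counts as true.

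Call a mark {\it good} if its ball is a tree disjoint from the balls of the other marks. Replace $f$ by $1$ at the other marks, and delete the revealed clauses outside the good balls. This can only increase $H$. Let $h(\sigma)$ be the resulting contribution of the marks and the revealed clauses.

We treat the unrevealed clauses by the interpolation of Franz and Leone and of Panchenko and Talagrand \cite{FL,PT}, at zero temperature (compare \cite{BGT,AM}). Let $(g_i)$ be a Poisson process of intensity $e^{-g}dg$ on the real line. For independent copies $\Delta_i$ of a bounded variable $\Delta$ one has
\be
\E\max_i(g_i+\Delta_i)=\E\max_ig_i+\ln\E e^{\Delta}.
\label{gumbel}
\ee
A {\it ghost} literal draws a survey $x$ and is then false with probability $x$, independently for each index $i$. At time $t\in[0,1]$ take Poisson numbers of three kinds of clauses:
\begin{itemize}
\item $K$ uniform literals, with mean $t\alpha_sN$;
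\item one uniform literal and $d$ new ghosts, with mean $(1-t)K\alpha_sN$;
\item $K$ new ghosts, with mean $td\alpha_sN$.
\end{itemize}
Literals of inner variables count as true in these clauses. Define
\[
\Psi(t)=\E\max_{i,\sigma}\big[g_i+h(\sigma)-\beta\,\#\{\text{such clauses violated by }(i,\sigma)\}\big]-\E\max_ig_i .
\]
One more clause lowers the maximum by the length of the set of $u\in[0,\beta]$ for which all pairs $(i,\sigma)$ within $u$ of the maximum violate it. Let $\chi_u$ and $\hat\chi_u$ be the probabilities that a uniform literal and a new ghost, respectively, are false for all those pairs. By convexity of the $K$th power,
\[
\Psi'(t)=-\alpha_sN\,\E\int_0^\beta\big(\chi_u^K-K\chi_u\hat\chi_u^{\,d}+d\,\hat\chi_u^K\big)\,du\le0 .
\]

At $t=1$, Eq.~(\ref{gumbel}) gives $\Psi(1)\ge\E H+d\alpha_sN\,\E\ln(1-x_1\cdots x_K)$. At $t=0$, each variable that is not inner has Poisson$(\lambda)$ potential warnings of each sign, each costing $\beta$ when violated. By (\ref{gumbel}), $\Psi(0)$ splits into a sum. A variable in no revealed ball contributes a constant $V_\beta\le0$. A good ball of shape $T$ contributes $\psi_\beta(T)\le\theta$. Each other mark contributes $\theta$, and the remaining variables contribute at most zero. As $\beta\to\infty$, monotone convergence gives
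\[
V_\beta\downarrow\E\ln z,\qquad
\psi_\beta(T)\downarrow\E\big[\ln z_T+\ln\langle e^{\theta f^*}\rangle\,\big|\,T\big]
\le\E\big[\ln z_T+(e^\theta-1)\langle f^*\rangle\,\big|\,T\big].
\]

Let $\pi_\kappa(T)$ be the limiting probability that a mark is good and has a ball of shape $T$. It increases to the probability of $T$ as $\kappa\to0$. The revealed balls cover on average at most $\kappa N\E|T|$ variables. Since $\psi_\beta-\theta\le0$, Fatou's lemma gives
\[
\limsup_{N\to\infty}\frac{\Psi(0)}N\le(1-\kappa\E|T|)V_\beta+\kappa\theta+\kappa\sum_T\pi_\kappa(T)\,[\psi_\beta(T)-\theta].
\]
Now let $\beta\to\infty$ and then $\kappa\to0$. The terms containing $\E|T|$ cancel by (\ref{tree}), and $\Psi(1)\le\Psi(0)$ becomes
\[
\lim_{\beta\to\infty}\limsup_{N\to\infty}\frac{\E H}{N}\le\Sigma+\kappa(e^\theta-1)\bar f+o(\kappa).
\]
Here $\Sigma=0$. We can therefore fix $\theta$ small, then $\kappa$ small, then $\beta$ large, so that $\limsup\E H/N\le\kappa\theta(\bar f+\epsilon/2)$.

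Changing one mark changes $H$ by at most $\theta$. Adding a random clause changes it by at most $\beta$ plus $\theta$ times the number of variables within distance $R$ of the clause. That number has a bounded second moment for $\alpha\le\alpha_s$. Hence $\E H/N$ is Lipschitz in $\alpha$, uniformly in $N$, and the variance of $H$ is $O(N)$. For small $\delta$ we get $H\le\kappa\theta(\bar f+3\epsilon/4)N$ w.h.p.\ at density $\alpha_s-\delta$. If some solution violates (\ref{local}), select it before drawing the marks. It then gives $H\ge\kappa\theta(\bar f+\epsilon-o(1))N$ with conditional probability tending to one. This proves (\ref{local}).

\paragraph*{The frozen phase ---}
Equation (\ref{local}) does not apply directly to the core, because whitening may creep along chains whose length grows with $N$. We therefore introduce a local quantity that treats long chains as already white. Fix an integer $L\ge1$. The {\it debt} of a variable under $\sigma$ is defined by $D_0(v)=L$ and
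\be
D_{n+1}(v)=\min\Big\{L,\ \Big(\sum_{c\ {\rm supported\ by}\ v}\ \min_{v'\in c\setminus v}D_n(v')-1\Big)_{\!+}\Big\}.
\label{debt}
\ee
Debts are integers, non-increasing in $n$, and $D_R(v)$ depends only on the ball of $v$. We take $f$ to be the indicator of $D_R(v)=0$ and establish two facts.

{\it (a) If $\mu<1$, then for every $\epsilon>0$ there is $L$ such that $\bar f\le1-\rho+\epsilon$ for all $R$.}

For the forced variables of the tree, define $\hat D=L$ at depth $R$. At smaller depths define $\hat D$ by (\ref{debt}), summing only over the child clauses that force $v$. In any satisfying assignment $v$ supports those clauses. By induction, $D_{R-j}(v)\ge\hat D(v)$ at depth $j$. So $f^*=1$ requires that the root is either not forced, or forced with $\hat D=0$.

Fix $\zeta>1$ with $\zeta\mu'<1$. Let $w_v$ be the average of $\zeta^{-\hat D(v)}$ times the indicator that $v$ is forced to falsify its parent clause, given that its subtree is satisfiable. For a clause $c$, put $\eta_c=\prod_{v'}x_{v'}$ and $w_c=\sum_{v'}w_{v'}\prod_{v''\ne v'}x_{v''}$, where $v'$ and $v''$ range over its children. Equation (\ref{debt}) implies
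\[
\zeta^{-\hat D(v)}\le\zeta^{-L}+\zeta\prod_{c\ {\rm forcing}\ v}\ \sum_{v'\in c\setminus v}\zeta^{-\hat D(v')},
\]
and therefore
\[
w_v\le\zeta^{-L}+\zeta\,\frac{b}{z}\sum_{J\ne\emptyset}\ \prod_{c\in J}w_c\prod_{c\notin J}(1-\eta_c).
\]
Here $b$ and $z$ are taken at $v$, and $c$ ranges over the child clauses that enter $a$.

Let $A_n=\E[w_v\phi(x_v)]$ for $v$ at depth $R-n$, with $\phi$ from (\ref{phi}). By the Mecke formula and (\ref{op}), the sets with $|J|=1$ contribute $\zeta\,\E[w_{v'}\cL\phi(x_{v'})]$ to $A_{n+1}$. For the larger sets we use $b/z\le1$ and $\E w_c\le dA_n$. This yields $A_0\le C\zeta^{-L}$ and
\[
A_{n+1}\le C\zeta^{-L}+\zeta\mu'A_n+\zeta C\big(e^{\lambda dA_n}-1-\lambda dA_n\big).
\]
The right side is increasing in $A_n$, its linear coefficient is below one, and its last term is of second order. For large $L$ we thus have $A_n\le\epsilon/2$ for all $n$. Hence $\bar f\le\E s+2A_R\le1-\rho+\epsilon$.

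{\it (b) For all $L$ and $\epsilon>0$ there is $R$ such that, for $\alpha\le\alpha_s$, w.h.p.\ every solution has at most $\epsilon N$ whitened variables with $D_R>0$.}

There are constants $\epsilon_1\in(0,\epsilon)$ and $\epsilon_2>0$ for which the formula w.h.p.\ has two properties.
\begin{itemize}
\item[(i)] For every set of $j$ variables, $1\le j\le\epsilon_1N$, fewer than $(1+\frac1{3L})j$ clauses contain two or more of them.
\item[(ii)] Fewer than $\lfloor\epsilon_1N\rfloor$ variables are within distance $L$ of any set of at most $\epsilon_2N$ variables.
\end{itemize}
For (i), the number of such clauses is Poisson with mean at most $\alpha_sK^2j^2/N$. A union bound gives a failure probability at most $\sum_j[{\rm const}\cdot(j/N)^{1/(3L)}]^j$, which is $o(1)$ for small $\epsilon_1$. For (ii), the squared degrees sum to $O(N)$ w.h.p. By Cauchy--Schwarz, $j$ variables then have $O(\sqrt{jN})$ neighbors, and we iterate this $L$ times.

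Take $R\ge4L/\epsilon_2$ and any solution. The total debt starts at $LN$, so for some $n<R$ at most $\epsilon_2N/4$ variables have $D_{n+1}\ne D_n$. Suppose that (b) fails. Fix a whitening order, and let $U$ consist of the first $\lfloor\epsilon_1N\rfloor$ whitened variables with $D_n>0$. Let $Q\subset U$ be the set of those with $D_{n+1}\ne D_n$.

In each clause supported by $v\in U$, pick a variable whitened before $v$. If it is in $U$, draw an arrow from $v$ to it. If not, it has $D_n=0$, and the clause contributes nothing to (\ref{debt}). So each $v\in U\setminus Q$ emits an arrow. If it emits only one, to $v'$, then $D_n(v')\ge D_n(v)+1$. Let $B$ be the set of variables in $U\setminus Q$ that emit at least two. From any variable of $U$, the arrows lead to $B\cup Q$ in at most $L-1$ steps. By (ii), $|B\cup Q|>\epsilon_2N$, whence $|B|>3|Q|$.

Keep two arrows from each variable of $B$, and follow them until they reach $B\cup Q$. The set $I$ of intermediate variables has $|I|\le2(L-1)|B|$. The set $B\cup Q\cup I\subset U$ therefore has size $j\le2L|B|$. The number of arrows kept inside it is
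\[
2|B|+|I|=j+|B|-|Q|\ge j+\tfrac23|B|\ge\big(1+\tfrac1{3L}\big)j .
\]
Different arrows come from different clauses. This contradicts (i) and proves (b).

Choose $L$ by (a), then $R$ by (b), then $\delta$ by (\ref{local}). At density $\alpha_s-\delta$, w.h.p.\ no solution has more than $(1-\rho+3\epsilon)N$ whitened variables. Monotonicity in $\alpha$ gives our first result.

{\it Let $K\ge3$ and $\mu<1$. For every $\epsilon>0$ there is $\delta>0$ such that, for $\alpha>\alpha_s-\delta$, w.h.p.\ the core of every solution contains at least $(\rho-\epsilon)N$ variables. In particular}
\be
\alpha_f<\alpha_s .
\label{main}
\ee

\paragraph*{Stability of the surveys ---}
We now prove that {\it $\mu<1$ and $\rho\ge0.936$ for all $K\ge4$.} In this section we write
\[
\omega=\lambda m^d,\quad r=\Big(\frac{m_2}{m}\Big)^{d-1},\quad t=\Big(\frac{m_2}{m}\Big)^{d}\ge m^d,\quad
\tau=\sqrt{1-t},\quad u=\omega\,\frac{1-\tau}{1+\tau},
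\]
and $F=\E s$, $g=\sqrt{ab}$, $\gamma=\E g$. Then $\E a=e^{-\omega}$. Jensen's inequality for the size-biased law of $\eta$ gives $\lambda\E\eta^j\ge\omega t^{j-1}$. Since $1-\sqrt{1-\eta}$ has non-negative Taylor coefficients,
\be
\gamma=\exp\big[-2\lambda\,\E(1-\sqrt{1-\eta})\big]\le e^{-\omega-u}.
\label{gamma}
\ee

We need two bounds on $F$. Both hold for an arbitrary input law, whose image under the SP map has mean $(1-F)/2$. From $s\le g/(2-g)\le g(1+g)/2$ we get
\be
F\le\tfrac12\big(e^{-\omega}+e^{-2\omega}\big).
\label{crude}
\ee
The second bound is
\be
F\le\frac{e^{-\omega-u}}2\left[1-\frac{2(e^u-1)^2}{1+e^{\omega t/\tau}-2e^u}\right]+\frac{e^{-2\omega}+e^{-3\omega+\omega t}}4 ,
\label{fine}
\ee
in which $\omega$ and $t$ may be replaced throughout by any positive lower bounds.

To prove it, note that one more factor $1-\eta$ in $a$ changes $s$ by $-s(1-q)\sum_{j\ge1}q^{j-1}\eta^j$, and symmetrically for $b$. Linear interpolation between two Poisson intensities then shows that lowering all the moments $\lambda\E\eta^j$ cannot lower $F$. So we may suppose that $a$ and $b$ are products of Poisson$(\omega/t)$ factors equal to $1-t$. With $c=(a+b)/(2g)\ge1$,
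\[
s=\frac{g}{2c}+\frac{g^4}{(a+b)z}\le\frac g{2c}+\frac{g^2+g^3}4 .
\]
Here $\E g=e^{-\omega-u}$, $\E g^2=e^{-2\omega}$ and $\E g^3\le\E a\,\E a^2=e^{-3\omega+\omega t}$. Under the law weighted by $g$, the means of $c$ and $c^2$ are $e^u$ and $(1+e^{\omega t/\tau})/2$. Under that law Cauchy--Schwarz gives $\E(1-1/c)\ge[\E(c-1)]^2/\E[c(c-1)]$, and (\ref{fine}) follows.

Next we bound $\mu$. Put
\[
P=d\lambda m^{d-1},\quad X=PF=P(1-2m),\quad W=Pe^{-\omega},\quad Y=\tfrac13X(W+2X),\quad Z=P\gamma\le We^{-u}.
\]
The column sums give $\mu\le W$. We claim also that
\be
\mu<1\quad\text{if}\quad rZ<1\quad\text{and}\quad(1-r)\Big[X+\frac{rY}{1-rZ}\Big]<1 .
\label{crit}
\ee

For $\phi_0(x)=(1-x)^{-1/2}$, substitution in (\ref{op}) gives
\[
\cG\phi_0(\eta)=\phi_0(\eta)\,\E\frac{s}{\sqrt{(1-p)(1-\eta q)}}\le\gamma\,\phi_0(\eta),
\]
because $s/(1-q)=a$ and $s/(1-p)=b$. Hence $(G^n)_{00}=\cG^n1(0)\le\gamma^n$. The matrix $G$ is bounded and symmetric on $\ell^2$, so its spectral measure at coordinate $0$ lies in $[-\gamma,\gamma]$. It follows that $(G^n)_{00}\le\gamma^{n-2}(G^2)_{00}$ for $n\ge2$. Since $G_{0j}=\E sp^j$, the Minkowski and Cauchy--Schwarz inequalities give
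\[
(G^2)_{00}-F^2\le\Big(\E\frac{sp}{\sqrt{1-p^2}}\Big)^2\le\E\frac{sp}{1-p}\;\E\frac{sp}{1+p}\le(e^{-\omega}-F)\,\frac F3 .
\]
The last step uses the symmetry between $p$ and $q$, and $\frac p{1+p}+\frac q{1+q}\le\frac23$. Thus $P^2(G^2)_{00}\le Y$.

Suppose $\mu\ge1$ and $rZ<1$. Taking absolute values in an eigenvector gives a non-zero $\varphi\ge0$ in $\ell^1$ with $\varphi\le\cL\varphi$ coefficientwise. Since $m_{i+1}\le m_2$ for $i\ge1$, the numbers $c_n=(G^n\varphi)_0$ obey
\[
c_n\le Pr\,c_{n+1}+P(1-r)\,c_1(G^n)_{00}.
\]
Also $c_1>0$ and $c_n\le\gamma^n\|\varphi\|_2$. Iteration gives
\[
1\le P(1-r)\sum_{n\ge1}(Pr)^{n-1}(G^n)_{00}\le(1-r)\Big[X+\frac{rY}{1-rZ}\Big],
\]
which proves (\ref{crit}).

One consequence does not involve $r$. The ratio $(1-\tau)/(1+\tau)$ is convex in $t$, so it lies above its tangent $\frac{125}{192}t-\frac16$ at $t=0.64$. For $K\ge4$ and $\omega\ge2.14$ this gives
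\[
re^{-u}\le t^{2/3}\exp\big[-2.14\big(\tfrac{125}{192}t-\tfrac16\big)\big]<0.45 .
\]
As $(1-r)(0.73+2.2r)<0.98$ for all $r$, we conclude that
\be
\mu<1\quad\text{if}\quad\omega\ge2.14,\quad X\le0.73,\quad Y\le2.2\,(1-0.45W).
\label{crit2}
\ee

It remains to bound $m$ from below. Any bound $m\ge m_*$ with $m_*\le1/2$ that is preserved by the SP map holds for $\nu$. In the ranges used below, $X$ and $W$ decrease with $m$.

For $K\ge6$, suppose $2m\ge1-1/(14d)$. Then $\omega\ge\frac{13}{14}K(\ln2-2^{-d})\ge0.61K$. Equation (\ref{crude}) gives $F\le1/(14d)$, so the bound is preserved. Then $\mu\le W=d\omega e^{-\omega}/m<0.97$. In both estimates the worst case is $K=6$.

For $K=5$, the bound $m\ge0.485$ gives $\omega\ge2.92$ and, by (\ref{crude}), $F<0.029$. It is therefore preserved. It gives $X\le0.73$, $W\le1.3$ and $Y\le0.68$, so (\ref{crit2}) applies.

\begin{table}[!ht]
\caption{\label{tab}Bounds for $K=4$, rounded in the safe direction. In each row, the first two entries are inserted in (\ref{fine}) to bound $F$, and hence $m=(1-F)/2$. The bounds on $X,W,Y$ follow from that on $m$. The bound on $Z$ is $We^{-u}$, with $u$ computed from the first two entries.}
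\begin{ruledtabular}
\begin{tabular}{ccccccccc}
$\omega\ge$ & $t\ge$ & $F\le$ & $m\ge$ & $X\le$ & $W\le$ & $Y\le$ & $Z\le$ & $r_0$\\
\hline
2.036 & 0.1025 & 0.0638 & 0.468  & 0.836 & 1.705 & 0.942 & 1.614 & 0.31\\
2.036 & 0.172  & 0.0599 & 0.470  & 0.790 & 1.675 & 0.858 & 1.522 & 0.39\\
2.062 & 0.243  & 0.0545 & 0.4727 & 0.728 & 1.634 & 0.750 & 1.416 & 0.49\\
2.098 & 0.343  & 0.0477 & 0.476  & 0.649 & 1.586 & 0.624 & -- & --
\end{tabular}
\end{ruledtabular}
\end{table}

For $K=4$ we use Table~\ref{tab}. The bound $m\ge0.468$ implies the first two entries of the first row, so it is preserved and holds for $\nu$. In each of the first three rows, the tabulated bounds satisfy (\ref{crit}) at $r=r_0$, with the left side of its last inequality below $0.99$. They then satisfy it for all $r\le r_0$. Indeed, $1-rZ-(1-r)[X(1-rZ)+rY]$ is positive at $0$ and at $r_0$, and it is concave because $Y<XZ$.

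Assume $\mu\ge1$. Each of these rows then forces $r>r_0$. Through $t=r^{3/2}$ and $\omega=\lambda m^3$, it supplies the first two entries of the next row. The last row gives $\omega\ge2.14$ and satisfies (\ref{crit2}), a contradiction. Hence $\mu<1$, and (\ref{main}) holds unconditionally for every $K\ge4$.

These estimates are too coarse for $K=3$. There the numerical solution of the SP equations shows stability for $\alpha>4.15$ \cite{MPR,MMZ}, a range that contains $\alpha_s$. We have no rigorous proof of this fact, and (\ref{main}) for 3-SAT depends on it. A stability condition on the same tree also enters the computer-assisted proof of \cite{AV2}, but we have not derived $\mu<1$ from it.

\paragraph*{The freezing transition at large $K$ ---}
To construct unfrozen solutions, delete from each clause a literal whose variable has the smallest index. A solution of the resulting $d$-SAT formula solves the original one. It can be whitened completely in the order $1,\dots,N$, since in every supported clause the deleted variable precedes the supporter.

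The shortened formula is not uniform. An ordered $d$-tuple of variables with smallest index $i$ occurs at rate at most $\alpha K i/N^{d}$. Split the variables into $J$ consecutive blocks of equal size, up to rounding, and round $i$ up to the end of its block. The shortened formula is then contained in a union of $J$ independent uniform $d$-SAT formulas. The $j$th of these lives on the last $j$ blocks and has a Poisson number of clauses with mean $\alpha KN(j/J)^d/J$.

We now use the convexity argument of Bayati, Gamarnik and Tetali \cite{BGT}. Replace each clause of the $j$th formula by a uniform clause inside one of its $j$ blocks, chosen at random. Given the other clauses, a uniform clause on a set of variables destroys all solutions with probability $\chi^d$, where $\chi$ is the fraction of literals of that set that are false in all solutions. Since $\chi^d$ is convex, no replacement increases the probability of satisfiability.

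After all replacements we have $J$ disjoint uniform formulas. Each has density at most $(\alpha K/J)\sum_{j\le J}(j/J)^{d-1}\le\alpha K(1/d+1/J)$. If $\alpha K/d<\alpha_s(d)$ and $J$ is a large constant, they are all satisfiable w.h.p. The original formula then has a solution with an empty core w.h.p.

For the converse we use a first moment, as in \cite{ART}, but we record the order of whitening. Put $J=\lceil K\ln K\rceil$ and $\xi=J/K^2$. If a solution has at least $\xi N$ whitened variables, divide the first of them, in whitening order, into $J$ blocks of size $\lfloor N/K^2\rfloor$. The assignment and the blocks can be chosen in at most $\exp\{N[\ln2+\xi(1+2\ln K)+o(1)]\}$ ways.

Each choice excludes the violated clauses. It also excludes every clause supported by a variable of block $j$ whose other variables all avoid blocks $1,\dots,j$. Up to $o(1)$, the excluded fraction of all clauses is
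\[
2^{-K}\Big[1+\frac1K\sum_{j=1}^J\Big(1-\frac j{K^2}\Big)^{K-1}\Big]
\ge2^{-K}\big[1+(1-K^{-2})^K-(1-\xi)^K\big]\ge2^{1-K}\Big(1-\frac1K\Big).
\]
A given choice thus survives with probability at most $\exp\{-\alpha N[2^{1-K}(1-1/K)-o(1)]\}$. A union bound completes our second result. {\it For every $K\ge4$,}
\be
\Big(1-\frac1K\Big)\,\alpha_s(K-1)\le\alpha_f(K)\le2^{K-1}\,\frac{\ln2+\xi(1+2\ln K)}{1-1/K}.
\label{large}
\ee
{\it Below the lower bound there is w.h.p.\ a solution with an empty core. Above the upper bound, w.h.p.\ every core contains at least $(1-\xi)N$ variables.}

Both bounds equal $2^{K-1}\ln2\,[1+O(K^{-1}\ln^2K)]$, so $\alpha_f/\alpha_s\to1/2$. This proves the prediction of \cite{BDSZ} and replaces the constant $4/5$ of \cite{ART} by the sharp one.

\paragraph*{Discussion ---}
The separation of freezing from satisfiability that was anticipated in \cite{AZ} follows from the stability of SP at the threshold. It is now a theorem for all $K\ge4$, which settles the cases $4\le K\le8$ left open in \cite{ART}. For 3-SAT it no longer depends on extrapolation from small formulas, but only on the inequality $\mu<1$ for an explicit operator. At large $K$ the factor $1/2$ has a simple origin: asking for an empty core costs about one literal per clause.

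The bound (\ref{local}) needs no stability and holds unconditionally in 3-SAT. For example, let $f$ indicate whitening within $R$ parallel rounds. A forced root is not whitened in that time, so $\bar f\le1-\rho$. Thus for any fixed $R$ and $\epsilon$, sufficiently close to $\alpha_s$, w.h.p.\ every solution still has $(\rho-\epsilon)N$ non-white variables after $R$ rounds.

Our argument gives no useful value for $\alpha_s-\alpha_f$ at small $K$, so it does not sharpen the numerical estimate of \cite{AZ}. A certified evaluation of $\mu$ for $K=3$, and the exact value of $\alpha_f$ at finite $K$, remain open.

\begin{thebibliography}{99}

\bibitem{Carenini} G. Carenini, Electronic Colloquium on Computational Complexity, Report 2026/229 (2026).

\bibitem{MPZ} M. M\'ezard, G. Parisi, and R. Zecchina, Science {\bf 297}, 812 (2002).

\bibitem{MMZ} S. Mertens, M. M\'ezard, and R. Zecchina, Random Struct. Algorithms {\bf 28}, 340 (2006).

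\bibitem{DSS} J. Ding, A. Sly, and N. Sun, Ann. of Math. {\bf 196}, 1 (2022).

\bibitem{AV1} D. Achlioptas and F. Vorobyev, {\it The random $k$-SAT threshold is at most the survey propagation prediction}, arXiv:2611.40512 (2026).

\bibitem{AV2} D. Achlioptas and F. Vorobyev, {\it The random $k$-SAT threshold}, arXiv:2612.21251 (2026).

\bibitem{AZ} J. Ardelius and L. Zdeborov\'a, {\it Exhaustive enumeration unveils clustering and freezing in random 3-SAT}, arXiv:0804.0362 (2008).

\bibitem{MPR} A. Montanari, G. Parisi, and F. Ricci-Tersenghi, J. Phys. A {\bf 37}, 2073 (2004).

\bibitem{Parisi} G. Parisi, arXiv:cs/0212047 (2002).

\bibitem{MMW} E. Maneva, E. Mossel, and M. J. Wainwright, J. ACM {\bf 54} (2007).

\bibitem{ART} D. Achlioptas and F. Ricci-Tersenghi, in {\it Proc. 38th STOC} (ACM, New York, 2006), pp. 130--139; arXiv:cs/0611052.

\bibitem{BDSZ} A. Braunstein, L. Dall'Asta, G. Semerjian, and L. Zdeborov\'a, {\it The large deviations of the whitening process in random constraint satisfaction problems}, arXiv:1602.01700 (2016).

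\bibitem{MR} M. Molloy and R. Restrepo, {\it Frozen variables in random boolean constraint satisfaction problems}, arXiv:1209.4829 (2012).

\bibitem{LP} G. Last and M. Penrose, {\it Lectures on the Poisson Process} (Cambridge University Press, 2017).

\bibitem{FL} S. Franz and M. Leone, J. Stat. Phys. {\bf 111}, 535 (2003).

\bibitem{PT} D. Panchenko and M. Talagrand, Probab. Theory Relat. Fields {\bf 130}, 319 (2004).

\bibitem{BGT} M. Bayati, D. Gamarnik, and P. Tetali, Ann. Probab. {\bf 41}, 4080 (2013).

\bibitem{AM} D. Achlioptas and R. Menchaca-Mendez, {\it Unsatisfiability bounds for random CSPs from an energetic interpolation method}, in {\it Proc. 39th ICALP} (Springer, 2012).

\end{thebibliography}

\end{document}
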